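\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Cor}{Cor}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathsf m}
\newcommand{\tm}{\mathsf t}
\newcommand{\kk}{\mathsf k}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
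\newcommand{\cR}{\mathcal R}

\title[Exponential mixing and strong positive recurrence]{Exponential mixing of frame flows is equivalent to strong positive recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be any Zariski dense discrete group of isometries of a rank one symmetric space whose Bowen--Margulis--Sullivan measure is finite. We prove that the frame flow is exponentially mixing if and only if the entropy at infinity is smaller than the topological entropy. The same criterion holds for Gibbs measures of H\"older potentials, and mixing is then exponential of all orders. Thus geometric finiteness, in the theorem of Li--Pan--Sarkar for real hyperbolic manifolds, is replaced by a necessary and sufficient condition. For sufficiency, we realize a localized Patterson measure as the stationary measure of a random walk by contractions, and run Dolgopyat's method with a Lyapunov weight. Necessity comes from a renewal inequality for the flow killed in a compact set.
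\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\X=G/K$ be a real, complex, quaternionic, or octonionic hyperbolic space of real dimension at least $2$, where $G$ is the identity component of its isometry group. Let $o=K$, and let $\Gamma<G$ be a non-elementary discrete subgroup. It may have torsion and need not be finitely generated. Write $\mathrm T^1(\X)=G/M$, and let $A=\{a_t:t\in\R\}$ be the subgroup which induces the geodesic flow by right translation. Its right action on $\Gamma\backslash G$ is the \emph{frame flow}.

A \emph{potential} is a $\Gamma$-invariant function $F:\mathrm T^1(\X)\to\R$ such that, for some $C,\beta_0>0$, we have $|F(v)-F(v')|\le Cd(v,v')^{\beta_0}$ whenever $d(v,v')\le1$. For a subset $\Gamma'\subset\Gamma$, let $\delta(\Gamma')$ be the abscissa of convergence of
\[
s\mapsto\sum_{\gamma\in\Gamma'}\exp\int_o^{\gamma o}(F-s).
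\]
We always assume that the pressure $\delta:=\delta(\Gamma)$ is finite. Let $\m$ be the $M$-invariant lift to $\Gamma\backslash G$ of the Gibbs measure of $F$ \cite{PPS15}, normalized to have mass $1$ if it is finite. For $F=0$, this is the Bowen--Margulis--Sullivan (BMS) measure and $\delta$ is the critical exponent of $\Gamma$.

For a nonempty compact set $\cC\subset\X$, let $\Gamma_\cC$ consist of those $\gamma\in\Gamma$ for which some geodesic segment from $\cC$ to $\gamma\cC$ meets $\Gamma\cC$ only inside $\cC\cup\gamma\cC$. Following Schapira--Tapie \cite{ST21} and Gou\"ezel--Schapira--Tapie \cite{GST23}, the pair $(\Gamma,F)$ is \emph{strongly positively recurrent (SPR)} if
\[
\delta^\infty:=\inf_\cC\delta(\Gamma_\cC)<\delta.
\]
The number $\delta^\infty$ is the pressure at infinity, or the entropy at infinity if $F=0$. SPR implies that $\m$ is finite \cite[Theorem 1.4]{GST23}.

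We recall what is known for $F=0$. For lattices, exponential mixing goes back to Moore \cite{Moo87} and Ratner \cite{Rat87}. Winter \cite{Win15} proved that the frame flow is mixing whenever $\Gamma$ is Zariski dense and $\m$ is finite. For the geodesic flow, an exponential rate was obtained by Stoyanov \cite{Sto11} in the convex cocompact case, by Li--Pan \cite{LP22} for geometrically finite real hyperbolic manifolds, and by Khalil \cite{Kha23} for all geometrically finite rank one spaces. For the frame flow, it was obtained by Mohammadi--Oh \cite{MO15} for large critical exponents, and by Sarkar--Winter \cite{SW21} and Chow--Sarkar \cite{CS22} in the convex cocompact case. Li--Pan--Sarkar \cite{LPS23} then treated all Zariski dense geometrically finite real hyperbolic manifolds. All of these exponential estimates assume geometric finiteness.

In this paper we determine exactly when exponential mixing holds. Write $(\phi\circ a_t)(g)=\phi(ga_t)$ and
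\[
\Cor_t(\phi,\psi)=\int_{\Gamma\backslash G}\phi\cdot(\psi\circ a_t)\,d\m-\m(\phi)\m(\psi).
\]
Let $C^\alpha(\Gamma\backslash G)$ be the space of bounded real $\alpha$-H\"older functions, for a left invariant Riemannian metric on $G$.

\begin{theorem}\label{thm:main}
Let $\Gamma<G$ be a Zariski dense discrete subgroup and $F$ be a potential with finite Gibbs measure. The following are equivalent.
\begin{enumerate}
\item The pair $(\Gamma,F)$ is SPR.
\item There is $C>0$ and, for every $\alpha\in(0,1]$, there is $\eta_\alpha>0$ such that
\[
|\Cor_t(\phi,\psi)|\le C\|\phi\|_{C^\alpha}\|\psi\|_{C^\alpha}e^{-\eta_\alpha t}
\qquad\text{for all $\phi,\psi\in C^\alpha(\Gamma\backslash G)$, $t>0$}.
\]
\item For every pair of $M$-invariant functions $\phi,\psi\in C_{\mathrm c}^\infty(\Gamma\backslash G)$, there is $\eta>0$ such that $\Cor_t(\phi,\psi)=O(e^{-\eta t})$ as $t\to+\infty$.
\end{enumerate}
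\end{theorem}

\subsection{Connections, applications, and further directions}
If $\Gamma$ is geometrically finite, then $(\Gamma,0)$ is SPR. Indeed, $\delta^\infty$ is then at most the largest critical exponent of a parabolic subgroup \cite{ST21}, which in a symmetric space is smaller than $\delta$ \cite{DOP00}. So Theorem~\ref{thm:main} contains \cite[Theorem 1.1]{LPS23}, and it gives the following extension, which was proposed in that paper.

\begin{corollary}
The frame flow of every Zariski dense geometrically finite rank one locally symmetric space is exponentially mixing for the BMS measure.
\end{corollary}

There are many geometrically infinite SPR groups, for instance among Schottky products \cite{ST21}. Moreover, every non-elementary $\Gamma$ admits SPR potentials \cite{GST23}. Hence \emph{every} Zariski dense discrete subgroup has an exponentially mixing Gibbs measure. The proof also gives the next two results.

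\begin{theorem}\label{thm:orders}
Suppose that $\Gamma$ is Zariski dense and $(\Gamma,F)$ is SPR. For every $\alpha\in(0,1]$, there are $C,\eta>0$ such that, for all $k\ge1$, $\phi_0,\dots,\phi_k\in C^\alpha(\Gamma\backslash G)$, and $t_0\le\dots\le t_k$,
\[
\Bigl|\m\Bigl(\prod_{j=0}^k\phi_j\circ a_{t_j}\Bigr)-\prod_{j=0}^k\m(\phi_j)\Bigr|
\le C\sum_{j=1}^ke^{-\eta(t_j-t_{j-1})}\prod_{i=0}^k\|\phi_i\|_{C^\alpha}.
\]
\end{theorem}

\begin{theorem}\label{thm:geodesic}
If condition (2) is restricted to $M$-invariant functions, that is, to the geodesic flow, then Theorem~\ref{thm:main} holds for every non-elementary discrete subgroup.
\end{theorem}

In discrete time, SPR is related to spectral gaps and exponential mixing by the work of Cyr--Sarig \cite{CyS09} on countable Markov shifts and of Buzzi--Crovisier--Sarig \cite{BCS25} on diffeomorphisms. For \emph{closed} manifolds of variable negative curvature, Wu \cite{Wu26} recently proved exponential mixing of all orders for ergodic frame flows and all H\"older potentials. For geometrically finite real hyperbolic manifolds, the theorem of \cite{LPS23} has been refined in two other directions: explicit rates when $\delta$ exceeds half the dimension of the boundary \cite{KKS26}, and uniformity over congruence covers \cite{Sar26}. We do not address explicit rates, uniformity over covers, or general pinched negative curvature.

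\subsection{Outline of the proof}
The coding used in \cite{LP22,LPS23} is built from the cusps, and an SPR group offers no such structure. We therefore allow cylinders to overlap. We multiply the Patterson measure by a bump function and show that the resulting measure $\nu$ satisfies $\nu=\sum_\gamma p(\gamma)\gamma_*\nu$, where $p$ is supported on contractions of a ball and has an exponential moment. The construction subtracts bumps scale by scale. This idea is due to Connell--Muchnik \cite{CM07}; for convex cocompact groups, exponential moments were obtained by Li \cite[Appendix]{LNP21} and Leclerc \cite{Lec24}. Here we subtract only at scales where the geodesic is in a compact set, and SPR supplies enough such scales.

Next we apply the method of Dolgopyat \cite{Dol98}. As in \cite{SW21,CS22,LPS23}, cancellation comes from a \emph{local non-integrability condition (LNIC)} and a \emph{non-concentration property (NCP)}. It is available only on cylinders whose size is comparable to the inverse of the frequency. In \cite{LPS23} this is handled by a uniform large deviation estimate and the technique of Tsujii--Zhang \cite{TZ23}. We instead weight each cylinder according to how far it overshoots the desired scale, in the manner of Harris' theorem \cite{HM11}. Combining this weight with local norms like those of Dyatlov--Jin \cite{DJ18} gives a single quantity which contracts at every step. No separation or doubling property is needed. For other treatments of overlaps, see \cite{ARW23,BS23}. A renewal theorem, proved by the Laplace transform method as in \cite{Li22,LPS23}, then yields exponential mixing.

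The converse is an analogue of Kendall's theorem on renewal sequences \cite{Ken59}. We kill orbits at a rate given by a compactly supported function. Exponential mixing gives an inequality for the survival probability which forces it to decay exponentially. Long excursions survive, so they must be exponentially rare.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains background. Sections~\ref{sec:LDP} and~\ref{sec:model} derive the symbolic model from SPR. Section~\ref{sec:LNIC} is the only place where Zariski density enters. The spectral bound is proved in Section~\ref{sec:Dolgopyat} and turned into exponential mixing in Sections~\ref{sec:renewal} and~\ref{sec:mixing}. Section~\ref{sec:converse} proves the converse, which depends only on Section~\ref{sec:prelim}, and then Theorem~\ref{thm:geodesic}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $\Gamma$ is non-elementary and $\m$ is a probability measure. Functions on $\Gamma\backslash G$ are identified with $\Gamma$-invariant functions on $G$. Implicit constants may depend on $G$, $\Gamma$, and $F$.

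\subsection{Rank one symmetric spaces}
Normalize the maximal sectional curvature of $\X$ to be $-1$. Then $\g=\bigoplus_{|j|\le2}\g_j$, where $\Ad(a_{-t})$ acts on $\g_j$ by $e^{jt}$. Here $\g_0$ is the Lie algebra of $AM$, the group $M$ is compact and connected, and $\g_{\pm2}=[\g_{\pm1},\g_{\pm1}]$. We have
\begin{equation}\label{eq:bracket}
[\g_{-1},\g_1]=\g_0.
\end{equation}
Indeed, $[\g_{-1},\g_1]\oplus\bigoplus_{j\ne0}\g_j$ is stable under bracketing with $\g_0$ and $\g_{\pm1}$, so it is an ideal of the simple algebra $\g$.

We use the inner product given by the Killing form and the Cartan involution, scaled so that the generator of $A$ has norm $1$. Each subgroup carries the induced left invariant metric, which on $AM$ is bi-invariant. For $\ell\in a_tM$, put $\tm(\ell)=t$. Let $d\ell$ be the product of $dt$ and the Haar probability measure of $M$. Let $N^\pm=\exp(\g_{\pm1}\oplus\g_{\pm2})$, and let $\pr:N^\pm\to\g_{\pm1}$ be the $\g_{\pm1}$-component of the logarithm. This is a homomorphism.

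Let $g^\pm\in\partial\X$ be the limits of $ga_to$ as $t\to\pm\infty$, and put $\infty=e^-$. For $x\ne\infty$, there is a unique $n_x\in N^+$ with forward endpoint $x$, and we identify $\partial\X\setminus\{\infty\}$ with $N^+$ in this way. It carries the Hamenst\"adt distance \cite[Appendix]{HP97}
\[
D(x,x')=\lim_{t\to+\infty}\exp\bigl(\tfrac12d(n_xa_to,n_{x'}a_to)-t\bigr).
\]
This distance is $N^+M$-invariant, and $a_t$ multiplies it by $e^{-t}$. Hence its closed balls are compact and connected, and the $\g_j$-component of $\log(n_x^{-1}n_{x'})$ is $O(D(x,x')^j)$ for $j=1,2$. Balls and Lipschitz functions in $N^+$ refer to $D$. We set $D(x,\infty)=+\infty$.

For $x\in N^+$ and $y\in\partial\X\setminus\{x\}$, let $n^-(y,x)\in N^-$ be the unique element such that
\[
g_{y,x}:=n_x\,n^-(y,x)^{-1}
\]
has backward endpoint $y$. The map $(y,x,\ell)\mapsto g_{y,x}\ell$, with $\ell\in AM$, is a diffeomorphism onto $\{g:g^+\ne\infty\}$. For fixed $y$, its image lies in one left coset of $N^+AM$. If $g\in G$ and $y=g^{-1}\infty\ne x$, comparing endpoints gives
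\begin{equation}\label{eq:cocycle}
g\,g_{y,x}=n_{gx}\,\sigma(g,x)\qquad\text{for some }\sigma(g,x)\in AM.
\end{equation}
Put $\tau(g,x)=\tm(\sigma(g,x))$. Since $AM$ normalizes $N^-$, we have $\sigma(gh,x)=\sigma(g,hx)\sigma(h,x)$. Since $d(gn_xa_to,n_{gx}a_{t+\tau(g,x)}o)\to0$, we also have
\begin{equation}\label{eq:conformal}
D(gx,gx')=e^{-(\tau(g,x)+\tau(g,x'))/2}D(x,x').
\end{equation}

For a bounded continuous function $\phi$ on $\Gamma\backslash G$, define
\[
\|\phi\|_\alpha^\pm=\|\phi\|_\infty+\sup_{g,\,h\ne e}\frac{|\phi(gh)-\phi(g)|}{d(e,h)^\alpha},
\]
where $h$ ranges over $N^+AM$ for the sign $+$ and over $N^-$ for the sign $-$. These norms are submultiplicative and at most $\|\phi\|_{C^\alpha}$. For $t\ge0$, $n\in N^-$, and $\tm(\ell)\ge0$,
\begin{equation}\label{eq:stable}
\|\phi\circ a_{\mp t}\|_\alpha^\pm\le\|\phi\|_\alpha^\pm,\qquad
|\phi(gn\ell)-\phi(g\ell)|\le\|\phi\|_\alpha^-\,d(e,n)^\alpha e^{-\alpha\tm(\ell)}.
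\end{equation}

Let $\Lambda$ be the limit set of $\Gamma$. Recall that $\Gamma$ acts minimally on $\Lambda$, and that the pairs of fixed points of its loxodromic elements are dense in $\Lambda\times\Lambda$. We also use \emph{fellow traveling}: if two geodesic segments have corresponding endpoints within distance $R$, then the first lies in the $1$-neighborhood of the second, except within distance $C(R)$ of its ends.

\subsection{Patterson densities and Gibbs measures}
Put $|\gamma|=d(o,\gamma o)$ and $W(\gamma)=\exp\int_o^{\gamma o}(F-\delta)$. Let $\cO_R(\gamma)$ be the set of $x\in\partial\X$ such that the ray $[o,x)$ meets $\overline B(\gamma o,R)$. The facts in this subsection are from \cite[Chapters 3 and 5]{PPS15}.

The Gibbs cocycle $C_x(p,q)=\lim_{z\to x}\bigl(\int_q^z(F-\delta)-\int_p^z(F-\delta)\bigr)$ is locally H\"older in $(x,p,q)$. There are finite measures $(\mu_p)_{p\in\X}$ with support $\Lambda$ such that $\gamma_*\mu_p=\mu_{\gamma p}$ and $d\mu_p/d\mu_q(x)=e^{-C_x(p,q)}$. We take $\mu_o$ to be a probability measure. Let $C^-$ and $\mu^-_p$ be the same objects for $v\mapsto F(-v)$. The lift of $\m$ to $G$ is
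\[
d\tilde\m(g)=e^{C^-_{g^-}(o,go)+C_{g^+}(o,go)}\,d\mu_o^-(g^-)\,d\mu_o(g^+)\,d\ell,
\]
where the exponential factor depends only on $(g^-,g^+)$. Moreover:
\begin{enumerate}
\item[(G1)] If $d(p,\gamma o)\le R$ and $d(q,\gamma'o)\le R$, then $\exp\int_p^q(F-\delta)\asymp_RW(\gamma^{-1}\gamma')$.
\item[(G2)] (Shadow lemma.) For large $R$, we have $\mu_o(\cO_R(\gamma))\asymp_RW(\gamma)$. Consequently, $\sum_{n\le|\gamma|<n+1}W(\gamma)\ll1$.
\item[(G3)] Since $\m$ is finite, the geodesic flow is ergodic.
\end{enumerate}

On $N^+$ we use the Radon measure $d\mu(x)=e^{C_x(o,n_xo)}d\mu_o(x)$. Then
\begin{equation}\label{eq:product}
d\tilde\m(g_{y,x}\ell)=\kk(y,x)\,d\mu_o^-(y)\,d\mu(x)\,d\ell
\end{equation}
with $\kk$ positive and locally H\"older. Fix $\beta\in(0,1]$ which is a H\"older exponent for $F$, $C$, and $\kk$. For $\gamma\in\Gamma$ and Borel $E\subset N^+\setminus\{\gamma^{-1}\infty\}$, we have $\mu(\gamma E)=\int_EJ(\gamma,x)\,d\mu(x)$, where $\log J(\gamma,x)=-C_x(\gamma^{-1}n_{\gamma x}o,n_xo)$.

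\subsection{Distortion estimates}
\begin{lemma}\label{lem:distortion}
Let $E\subset N^+$ and $Y\subset\partial\X$ be disjoint compact sets. The following hold uniformly for $x,x'\in E$ and $g\in G$ with $y=g^{-1}\infty\in Y$.
\begin{enumerate}
\item The element $n^-(y,x)$ is bounded, and $d(\sigma(g,x),\sigma(g,x'))\ll D(x,x')$.
\item If $D(x,x')$ is small, then
\[
\sigma(g,x)^{-1}\sigma(g,x')=\exp\bigl([\pr n^-(y,x),\pr x'-\pr x]+O(D(x,x')^2)\bigr).
\]
\item If $g\in\Gamma$ and $\tau(g,\cdot)\ge0$ on $E$, then $|\log J(g,x)-\log J(g,x')|\ll D(x,x')^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle}, $\sigma(g,x)^{-1}\sigma(g,x')$ is the $AM$-component of $g_{y,x}^{-1}g_{y,x'}\in N^+AM$. It is thus smooth in $(y,x,x')$, and (1) follows by compactness.

Put $u=n^-(y,x)$ and $n=n_x^{-1}n_{x'}$. The same element is the $AM$-component of $unu^{-1}$ in $N^+AMN^-$. So its logarithm is the $\g_0$-component of $\Ad(u)\log n$, up to $O(\|\log n\|^2)$. Now $\log n=\pr n+O(D(x,x')^2)$, and the $\g_0$-component of $\Ad(u)\pr n$ is $[\pr u,\pr n]$. This proves (2).

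For (3), the cocycle property of $C$ and \eqref{eq:cocycle} give
\[
\log J(g,x)=\int_0^{\tau(g,x)}(F(n_{gx}a_t)-\delta)\,dt-C_x(g_{y,x}o,n_xo).
\]
The last term is uniformly H\"older. By \eqref{eq:conformal}, $d(n_{gx}a_t,n_{gx'}a_t)\ll e^{t-\tau(g,x)}D(x,x')$ for $t\le\tau(g,x)$. Finally, $\tau(g,\cdot)$ is Lipschitz, and the integrand is bounded for $t=\tau(g,x)+O(1)$ by \eqref{eq:cocycle} and $\Gamma$-invariance. So the integral is uniformly H\"older too.
\end{proof}

\section{Large deviation property}\label{sec:LDP}
The next proposition is the only consequence of SPR that we use. Closely related estimates appear in \cite[Sections 5 and 7]{GST23}. Write $\Gamma_R=\Gamma_{\overline B(o,R)}$.

\begin{proposition}\label{prop:LDP}
If $(\Gamma,F)$ is SPR, then there are $R_1,c>0$ such that:
\begin{enumerate}
\item for every compact $E\subset N^+$,
\[
\mu\bigl\{x\in E:\#\{1\le k\le n:d(n_xa_ko,\Gamma o)\le R_1\}<n/3\bigr\}\ll_Ee^{-cn};
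\]
\item $\m\{g:d(ga_ko,\Gamma o)>R_1\text{ for all }k=0,\dots,n\}\ll e^{-cn}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\cC$ with $\delta(\Gamma_\cC)<\delta$. Take $R$ so large that (G2) holds and $B(o,R-1)$ contains $\cC$ and meets a geodesic with both ends in $\Lambda$. Fix $z\in\cC$. If $\gamma\in\Gamma_R$, then by fellow traveling $[z,\gamma z]$ meets $\Gamma\cC$ only at bounded distance from its ends. So, for large $|\gamma|$, we have $g^{-1}\gamma g'\in\Gamma_\cC$ with $g,g'$ in a fixed finite set. By (G1), there is $\eta>0$ such that
\begin{equation}\label{eq:gap}
\sum_{\gamma\in\Gamma_R}W(\gamma)e^{2\eta|\gamma|}<\infty.
\end{equation}
An \emph{excursion} of a geodesic is a maximal open time interval on which its distance to $\Gamma o$ exceeds $R$. By (G3), almost every geodesic enters $\Gamma B(o,R-1)$ at arbitrarily large positive and negative times, so its excursions are bounded. Since asymptotic rays converge, the excursions of $[o,x)$ are bounded for $\mu_o$-almost every $x$.

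Fix integers $0=t_0\le s_1\le t_1\le\dots\le s_k\le t_k$. Suppose that $[o,x)$ has $k$ excursions, in increasing order, whose endpoints have integer parts $s_i,t_i$. Choose $g_i,g_i'\in\Gamma$ with orbit points within $R$ of these endpoints, and put $g_0'=e$. Then $g_i^{-1}g_i'\in\Gamma_R$ has length $t_i-s_i+O(1)$, and $(g_{i-1}')^{-1}g_i$ has length $s_i-t_{i-1}+O(1)$. Also $x\in\cO_R(g_k')$, and by (G1),
\[
W(g_k')\le C^k\prod_{i=1}^kW((g_{i-1}')^{-1}g_i)\,W(g_i^{-1}g_i').
\]
Summing with (G2) and \eqref{eq:gap}, the set of such $x$ has $\mu_o$-measure at most $\prod_iC'e^{-2\eta(t_i-s_i)}$.

Let $L\ge2$, and let $X_n(x)$ be the total length of the excursions of $[o,x)$ which start before time $n$ and have length at least $L$. Then
\[
\int e^{\eta X_n}d\mu_o\le\sum_k\binom nk\Bigl(C'\sum_{l\ge L-1}e^{\eta(l+1)-2\eta l}\Bigr)^k\le(1+C''e^{-\eta L})^n.
\]
Fix $L$ so that this is at most $e^{\eta n/4}$. Outside a set of measure $e^{-\eta n/4}$ we have $X_n\le n/2$, so the ray spends at least half of $[0,n]$ within $R+L$ of $\Gamma o$. For $x\in E$, the ray $n_xa_to$ is within distance $1$ of $[o,x)$ after a bounded time, up to a bounded time shift. Also $\mu\asymp\mu_o$ on $E$. This proves (1) with $R_1=R+L+2$.

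Almost every point in the set in (2) lies on a bounded excursion of length at least $n$. Lift it so that the excursion runs from $\overline B(o,R)$ to $\overline B(\gamma o,R)$. Then $\gamma\in\Gamma_R$, $|\gamma|\ge n-2R$, and $g^+\in\cO_{2R}(\gamma)$. The density of $\tilde\m$ is bounded on geodesics meeting $\overline B(o,R)$. So the lifts associated with $\gamma$ have measure $O((1+|\gamma|)W(\gamma))$, and (2) follows from \eqref{eq:gap}.
\end{proof}

\section{Symbolic model for the frame flow}\label{sec:model}
In Sections~\ref{sec:model}--\ref{sec:mixing} we assume the conclusions of Proposition~\ref{prop:LDP}. For a closed ball $B\subset N^+$, let $kB$ be the concentric closed ball with $k$ times the radius.

\begin{proposition}\label{prop:model}
There are a closed ball $B\subset N^+$ centered on $\Lambda$, with $\Lambda\not\subset3B$, and a probability measure $\nu=\theta\mu$, where $\theta\ge0$ is Lipschitz and positive exactly on the corresponding open ball, with the following properties. Put $S(\gamma)=\min_B\tau(\gamma,\cdot)$. For every compactly supported Lipschitz function $f\ge0$ on $N^+$, there is a finite measure $q_f$ on $\Gamma$ such that:
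\begin{enumerate}
\item $f\mu=\sum_\gamma q_f(\gamma)\,\gamma_*\nu$;
\item if $q_f(\gamma)>0$, then $\gamma(2B)\subset\{f>0\}$ and $S(\gamma)\ge1$;
\item $\sum_\gamma q_f(\gamma)e^{\epsilon S(\gamma)}<\infty$ for some $\epsilon>0$;
\item for every open $Y\subset\partial\X\setminus3B$ meeting $\Lambda$, there is $h$ with $q_\theta(h)>0$ and $h^{-1}(\partial\X\setminus B)\subset Y$.
\end{enumerate}
\end{proposition}

\subsection{Decomposition into finitely many types of bumps}
Since $\Gamma$ does not fix $\infty$, there is a compact set $\cK\subset\{g:g^+\in\Lambda\setminus\{\infty\}\}$ such that $\Gamma\cK$ contains every $g$ with $g^+\in\Lambda$ and $d(go,\Gamma o)\le R_1$. Fix $z_*\in\Lambda\setminus\{\infty\}$. Choose $r>0$ so small that $\Lambda\not\subset\overline B(z_*,3r)$ and $D(g^+,g^-)>4r$ for all $g\in\cK$. Choose a finite set $Z\subset\Lambda\setminus\{\infty\}$ containing $z_*$ such that $D(g^+,Z)\le r/2$ for all $g\in\cK$.

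For $z\in Z$, put $B_z=\overline B(z,r)$. Let $\theta_z$ be the multiple of $\max\{r-D(\cdot,z),0\}$ for which $\nu_z=\theta_z\mu$ is a probability measure. We take $(B,\theta,\nu)=(B_{z_*},\theta_{z_*},\nu_{z_*})$.

\begin{lemma}\label{lem:bumps}
For $f$ as above, there is a finite measure $P_f$ on $\Gamma\times Z$ such that
\[
f\mu=\sum P_f(\gamma,z)\,\gamma_*\nu_z,\qquad\sum P_f(\gamma,z)e^{\epsilon\tau(\gamma,z)}<\infty\quad\text{for some }\epsilon>0.
\]
If $P_f(\gamma,z)>0$, then $\gamma^{-1}\infty\notin3B_z$, $\gamma(2B_z)\subset\{f>0\}$, and $\tau(\gamma,\cdot)\ge1$ on $2B_z$. Conversely, for each $c>0$, we have $P_f(\gamma,z)>0$ whenever $\gamma^{-1}\infty\notin3B_z$, $f(\gamma z)\ge c$, and $\tau(\gamma,z)$ is large enough.
\end{lemma}

\begin{proof}
For a constant $C_0\ge1$, define the finite sets
\[
\cA_n=\{(\gamma,z):\gamma^{-1}\infty\notin3B_z,\ |\tau(\gamma,z)-n|\le C_0,\ f(\gamma z)\ge e^{-n/2}\}.
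\]
We use only $n\ge n_0$, where $n_0$ is large in terms of $f$ and $C_0$.

\emph{Step 1: geometry.} Let $(\gamma,z)\in\cA_n$. By Lemma~\ref{lem:distortion} and \eqref{eq:conformal}, $\gamma$ multiplies distances in $2B_z$ by a factor $\asymp e^{-n}$. Thus $f\ge e^{-n/2}/2$ on $\gamma(2B_z)$, and on this set
\begin{equation}\label{eq:logf}
|\log f(x)-\log f(x')|\le2\Lip(f)e^{n/2}D(x,x')\le(e^nD(x,x'))^\beta.
\end{equation}
As balls are connected, the distance from $\gamma B_z$ to the complement of $\gamma(2B_z)$ is $\gg e^{-n}$. If $x\in\gamma B_z$, then $\gamma^{-1}n_xa_n$ lies in a fixed compact set by \eqref{eq:cocycle}. By discreteness, the sets $\gamma B_z$ with $(\gamma,z)\in\cA_n$ have overlap bounded independently of $n$.

Call $n$ a \emph{return time} of $x\in\Lambda\setminus\{\infty\}$ if $d(n_xa_no,\Gamma o)\le R_1$. In that case $n_xa_n=\gamma g$ with $\gamma\in\Gamma$ and $g\in\cK$. Choose $z$ with $\gamma^{-1}x=g^+\in\frac12B_z$. Then $\gamma^{-1}\infty=g^-\notin3B_z$. By \eqref{eq:cocycle} and compactness of $\cK$, we have $\tau(\gamma,z)=n+O(1)$, with a constant independent of $f$. Let $C_0$ exceed this constant. Then
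\begin{equation}\label{eq:cover}
n\text{ is a return time of }x\text{ and }f(x)\ge2e^{-n/2}\quad\Longrightarrow\quad x\in\bigcup_{\cA_n}\gamma(\tfrac12B_z).
\end{equation}

\emph{Step 2: subtraction.} For $(\gamma,z)\in\cA_n$, define $\theta_{\gamma,z}(\gamma x)=\theta_z(x)J(\gamma,z)/J(\gamma,x)$ for $x\in2B_z$, and $\theta_{\gamma,z}=0$ elsewhere. Then $\theta_{\gamma,z}\mu=J(\gamma,z)\gamma_*\nu_z$. For a small $\kappa>0$, put $f_{n_0-1}=f$ and
\[
f_n=f_{n-1}-\kappa\sum_{(\gamma,z)\in\cA_n}f_{n-1}(\gamma z)\,\theta_{\gamma,z}.
\]
We claim that $f_n=fe^{-\varphi_n}$, where $\varphi_n\ge0$ has $\beta$-H\"older constant at most $e^{\beta n}$ on $N^+$.

Assume this for $n-1$. By \eqref{eq:logf}, $\log f_{n-1}$ has H\"older constant at most $2e^{\beta n}$ on each $\gamma(2B_z)$. Consider the function $\theta_{\gamma,z}f_{n-1}(\gamma z)/f_{n-1}$, extended by zero. By Step 1 and Lemma~\ref{lem:distortion}(3), it is bounded, is at least some $c_1>0$ on $\gamma(\frac12B_z)$, and has H\"older constant $O(e^{\beta n})$ on $N^+$. By bounded overlap, the sum $\Theta_n$ of these functions satisfies $\Theta_n\le C$ and has H\"older constant at most $Ce^{\beta n}$. The constants $c_1$ and $C$ depend on neither $n$ nor $\kappa$. We have $f_n=f_{n-1}(1-\kappa\Theta_n)$. If $2\kappa C\le1-e^{-\beta}$, then $\varphi_n=\varphi_{n-1}-\log(1-\kappa\Theta_n)$ has H\"older constant at most $e^{\beta(n-1)}+2\kappa Ce^{\beta n}\le e^{\beta n}$. This proves the claim.

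\emph{Step 3: decay.} Let $n\ge6n_0$. Suppose that $x\in\Lambda$ satisfies $f(x)\ge2e^{-n/12}$ and has at least $n/3$ return times in $[1,n]$. At least $n/6$ of them are at least $n/6$, and \eqref{eq:cover} applies to each of these. Hence $f_n(x)\le(1-\kappa c_1)^{n/6}f(x)$. By Proposition~\ref{prop:LDP}(1), $\mu(f_n)$ decays exponentially. Therefore $f\mu$ is the sum of all the subtracted measures, and this defines $P_f$. The mass subtracted at stage $n$ is at most $\mu(f_{n-1})$, which gives the exponential moment. The support of $P_f$ is exactly $\bigcup_{n\ge n_0}\cA_n$, which gives the remaining assertions.
\end{proof}

\subsection{Inducing on one type}
\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $z\in Z$ and let $Y$ be as in (4). Take a loxodromic $h\in\Gamma$ with attracting point in the open ball $B(z,r/2)$ and repelling point in $Y$. For large $k$, we have $h^{-k}(\partial\X\setminus B_z)\subset Y$ and $h^k(2B)\subset\frac12B_z$. Also $\tau(h^k,z_*)\to\infty$ by \eqref{eq:conformal}. By Lemma~\ref{lem:bumps},
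\begin{equation}\label{eq:access}
P_{\theta_z}(h^k,z_*)>0\qquad\text{for all large }k.
\end{equation}

We may assume $\mu(f)=1$. Consider the Markov chain $(\gamma_i,z_i)_{i\ge1}$ with initial law $P_f$ and transition law $P_{\theta_{z_i}}$ from $(\gamma_i,z_i)$. Let $I$ be the first $i$ with $z_i=z_*$. Since $Z$ is finite, \eqref{eq:access} gives $\mathbb P(I=k)\ll e^{-ck}$ for some $c>0$, and $I<\infty$ almost surely. Let $q_f$ be the law of $\gamma_1\cdots\gamma_I$.

Induction on $k$ gives $f\mu=\E[(\gamma_1\cdots\gamma_{I\wedge k})_*\nu_{z_{I\wedge k}}]$, and (1) follows as $k\to\infty$. Property (2) holds because $\gamma_{i+1}(2B_{z_{i+1}})\subset B_{z_i}$. Property (4) follows from \eqref{eq:access} with $z=z_*$. For (3), put $s_i=\max_{B_{z_i}}\tau(\gamma_i,\cdot)$, so that $S(\gamma_1\cdots\gamma_I)\le s_1+\dots+s_I$. For small $\epsilon$, the conditional expectation of $e^{2\epsilon s_i}$ given the past is at most $e^{c/2}$. By the Cauchy--Schwarz inequality, $\E e^{\epsilon(s_1+\dots+s_I)}\ll\sum_ke^{-ck/2}e^{ck/4}<\infty$.
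\end{proof}

\subsection{The Bernoulli shift}
Let $p=q_\theta$ and $\cH=\supp p$. Thus $p$ is a probability measure and $\nu=\sum p(\gamma)\gamma_*\nu$. Fix $\epsilon_0>0$ with $\sum p(\gamma)e^{\epsilon_0S(\gamma)}<\infty$.

A \emph{word} $w=(\gamma_1,\dots,\gamma_n)\in\cH^n$, where $n\ge0$, acts as $\gamma_1\cdots\gamma_n$ and has probability $p(w)=\prod p(\gamma_i)$. Every word maps $2B$ into itself, so $w^{-1}\infty\notin2B$, and Lemma~\ref{lem:distortion} applies on $B$ uniformly in $w$. Hence there is $C_1\ge1$ such that, for all words $v,w$ and $x,x'\in B$,
\begin{equation}\label{eq:words}
\begin{gathered}
d(\sigma(w,x),\sigma(w,x'))\le C_1D(x,x'),\qquad D(wx,wx')\le e^{-S(w)}D(x,x'),\\
S(w)\le\tau(w,x)\le S(w)+C_1,\qquad0\le S(vw)-S(v)-S(w)\le C_1.
\end{gathered}
\end{equation}
In particular, $S$ increases by at least $1$ when a letter is appended.

From now on $\E$ refers to a sequence $\omega=(\gamma_1,\gamma_2,\dots)$ of independent letters of law $p$, and $T$ is the shift. The nested sets $\gamma_1\cdots\gamma_nB$ shrink to a point $x(\omega)$. By stationarity, $x(\omega)$ has law $\nu$.

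\section{Local non-integrability and non-concentration}\label{sec:LNIC}
In Sections~\ref{sec:LNIC}--\ref{sec:mixing}, $\Gamma$ is Zariski dense. Then $\Lambda$ is Zariski dense in the irreducible real algebraic variety $\partial\X$. So is every nonempty relatively open subset of $\Lambda$, since finitely many of its translates cover $\Lambda$.

We say that vectors $Z_1,\dots,Z_k$ \emph{$c$-span} a Euclidean space if $\max_i|\langle\xi,Z_i\rangle|\ge c$ for all unit vectors $\xi$. By duality, every unit vector is then a linear combination of the $Z_i$ with coefficients at most $1/c$ in absolute value.

\begin{proposition}[LNIC]\label{prop:LNIC}
There are $c>0$ and $j_0\in\N$ such that, for every $m\ge1$, there are $w_0,\dots,w_{j_0}\in\cH^m$ with the following property. For all $x\in B$, the vectors
\[
\pr n^-(w_j^{-1}\infty,x)-\pr n^-(w_0^{-1}\infty,x),\qquad1\le j\le j_0,
\]
$c$-span $\g_{-1}$.
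\end{proposition}

\begin{proof}
For $x\in B$ and a unit vector $\xi\in\g_{-1}$, the function $y\mapsto\langle\xi,\pr n^-(y,x)\rangle$ is rational and nonconstant. So it is nonconstant on $\Lambda\setminus3B$. By compactness in $(x,\xi)$, there are $y_0,\dots,y_{j_0}\in\Lambda\setminus3B$ and $c>0$ such that the vectors $\pr n^-(y_j,x)-\pr n^-(y_0,x)$ $2c$-span $\g_{-1}$ for all $x\in B$. They still $c$-span if each $y_j$ moves in a small neighborhood $Y_j$. Let $h_j\in\cH$ be given by Proposition~\ref{prop:model}(4) for $Y_j$. Any word $w_j$ of length $m$ ending in $h_j$ satisfies $w_j^{-1}\infty\in h_j^{-1}(\partial\X\setminus B)\subset Y_j$.
\end{proof}

\begin{proposition}[NCP]\label{prop:NCP}
There are $c>0$ and words $u_0,\dots,u_{k_0}$ such that, for every word $v$ and all points $x_k\in vu_kB$, the vectors $e^{S(v)}(\pr x_k-\pr x_0)$, $1\le k\le k_0$, $c$-span $\g_1$.
\end{proposition}

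\begin{proof}
Let $Y$ be the closure of $\partial\X\setminus2B$. For $y\in Y$ and a unit vector $\xi\in\g_1$, the function $x\mapsto\langle\xi,\pr(g_{y,z_*}^{-1}x)\rangle$ is rational, nonconstant, and defined on $B$. So it is nonconstant on $\supp\nu$. By compactness, there are $c'>0$ and relatively open sets $U_0,\dots,U_{k_0}\subset B$ meeting $\supp\nu$ such that the vectors $\pr(g_{y,z_*}^{-1}x_k')-\pr(g_{y,z_*}^{-1}x_0')$ $c'$-span $\g_1$ for all $y\in Y$ and $x_k'\in U_k$. Since $x(\omega)$ has law $\nu$, each $U_k$ contains some $u_kB$.

Let $y=v^{-1}\infty\in Y$. By \eqref{eq:cocycle}, $v=n_{vz_*}\sigma(v,z_*)g_{y,z_*}^{-1}$, so
\[
\pr(vx)=\pr(vz_*)+\Ad(\sigma(v,z_*))\pr(g_{y,z_*}^{-1}x).
\]
On $\g_1$, the map $\Ad(\sigma(v,z_*))$ is a similarity of ratio $e^{-\tau(v,z_*)}\ge e^{-S(v)-C_1}$. The proposition follows.
\end{proof}

\section{Dolgopyat's method}\label{sec:Dolgopyat}
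Decompose the left regular representation of $M$ into isotypic components, $L^2(M)=\widehat\bigoplus_\rho V_\rho$. For $b\in\R$, let $\rho_b$ be the representation of $AM$ on $V_\rho$ in which $a_t$ acts by $e^{ibt}$. The Casimir operator is scalar on $V_\rho$. So, for an orthonormal basis $(W_i)$ of $\g_0$,
\begin{equation}\label{eq:Casimir}
\sum_i\|d\rho_b(W_i)\xi\|^2=|\rho_b|^2\|\xi\|^2\quad(\xi\in V_\rho),\qquad|\rho_b|^2=b^2+|\rho|^2,
\end{equation}
where $|\rho|^2$ is the Laplace eigenvalue of $V_\rho$. In particular, $\rho_b$ is $|\rho_b|$-Lipschitz in operator norm. As $M$ is compact and connected, $\inf_{\rho\ne1}|\rho|>0$.

For $s=a+ib$ with $a\ge-\epsilon_0$, the \emph{transfer operator with holonomy} acts on bounded functions $H:B\to V_\rho$ by
\[
\cM_{s,\rho}H(x)=\sum_{\gamma\in\cH}p(\gamma)e^{-a\tau(\gamma,x)}\rho_b(\sigma(\gamma,x))^{-1}H(\gamma x).
\]
Its $n$-th power is the same sum over $\cH^n$. Put $\|H\|_{\Lip}=\|H\|_\infty+\Lip(H)$.

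\begin{theorem}\label{thm:spectral}
For every $b_0>0$, there are $\epsilon_1,\eta,C>0$ such that, if $s=a+ib$ with $|a|\le\epsilon_1$ and $|\rho_b|\ge b_0$, then
\[
\|\cM_{s,\rho}^nH\|_{L^2(\nu)}\le Ce^{-\eta n}\|H\|_{\Lip}\qquad\text{for all $n\ge0$ and $H\in\Lip(B,V_\rho)$}.
\]
\end{theorem}

We first treat $a=0$. Write $\pi=\rho_b$ and $\cM=\cM_{ib,\rho}$. Constants may depend on $b_0$, but never on $\pi$.

\subsection{Local norms and cancellation}
For a word $v$, define
\[
N_v(H)=\max\Bigl\{\sup_{vB}\|H\|,\ \frac{\Lip(H|_{vB})}{4C_1|\pi|}\Bigr\}.
\]
This does not increase when letters are appended to $v$. Let $m\ge2$. For $w\in\cH^m$, put $H_w(x)=\pi(\sigma(w,x))^{-1}H(wx)$. By \eqref{eq:words}, on $vB$ the function $H_w$ is bounded by $N_{wv}(H)$ and has Lipschitz constant at most $(1+4e^{-m})C_1|\pi|N_{wv}(H)$. Put
\[
\overline N_v^{\,2}=\sum_{w\in\cH^m}p(w)N_{wv}(H)^2.
\]
Since $\cM^mH=\sum_wp(w)H_w$, we obtain
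\begin{equation}\label{eq:LY}
\sup_{vB}\|\cM^mH\|\le\overline N_v,\qquad\frac{\Lip(\cM^mH|_{vB})}{4C_1|\pi|}\le\tfrac12\overline N_v.
\end{equation}

\begin{lemma}\label{lem:cancel}
There are $t_0>|\log b_0|$ and $m_0\ge2$ such that, for all $m\ge m_0$ and $R_0>0$, there is $c\in(0,\frac12)$ with the following property. If $0\le S(v)-\log|\pi|-t_0\le R_0$, then for every Lipschitz $H$ there is $0\le k\le k_0$ with
\[
N_{vu_k}(\cM^mH)^2\le(1-c)\overline N_v^{\,2}.
\]
\end{lemma}

\begin{proof}
Let $w_j\in\cH^m$ be given by Proposition~\ref{prop:LNIC}. Put $c=\zeta^2\min_jp(w_j)$, with $\zeta\in(0,\frac12)$ to be chosen. Write $\overline H=\cM^mH$ and $\overline N=\overline N_v$, and suppose that the conclusion fails. By \eqref{eq:LY}, there are points $x_k\in vu_kB$ with $\|\overline H(x_k)\|^2>(1-c)\overline N^2$ for all $k$. In particular $\overline N>0$. For $x\in vB$, we have the variance identity
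\[
\overline N^2-\|\overline H(x)\|^2=\sum_wp(w)\Bigl(\bigl(N_{wv}(H)^2-\|H_w(x)\|^2\bigr)+\|H_w(x)-\overline H(x)\|^2\Bigr),
\]
in which all terms are nonnegative. Hence, for all $j$ and $k$,
\begin{equation}\label{eq:aligned}
\|H_{w_j}(x_k)-\overline H(x_k)\|\le\zeta\overline N,\qquad N_{w_jv}(H)\le2\overline N.
\end{equation}

Put $\lambda=|\pi|e^{-S(v)}\in[e^{-t_0-R_0},e^{-t_0}]$. The implicit constants below are independent of $t_0,m,R_0,\zeta$. We have $D(x_0,x_k)\ll e^{-S(v)}$, so \eqref{eq:aligned} gives $\|H(w_jx_k)-H(w_jx_0)\|\ll e^{-m}\lambda\overline N$. Thus
\[
H_{w_j}(x_k)=\pi\bigl(\sigma(w_j,x_0)^{-1}\sigma(w_j,x_k)\bigr)^{-1}H_{w_j}(x_0)+O(e^{-m}\lambda\overline N).
\]
Let $Y_j=\pr n^-(w_j^{-1}\infty,x_0)$ and $Z_k=\pr x_k-\pr x_0$. Since $|\pi|e^{-2S(v)}\le\lambda^2/b_0$, Lemma~\ref{lem:distortion}(2) and \eqref{eq:aligned} give
\[
\overline H(x_k)=\overline H(x_0)-d\pi([Y_j,Z_k])\overline H(x_0)+O\bigl((\lambda^2+e^{-m}\lambda+\zeta)\overline N\bigr).
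\]
Subtracting the same equation for $j=0$, we get
\[
\|d\pi([Y_j-Y_0,Z_k])\overline H(x_0)\|\ll(\lambda^2+e^{-m}\lambda+\zeta)\overline N.
\]
By \eqref{eq:bracket}, LNIC, and NCP, each $W_i$ is a linear combination of the $[Y_j-Y_0,Z_k]$ with coefficients $O(e^{S(v)})$. Using \eqref{eq:Casimir} and $\|\overline H(x_0)\|\ge\overline N/2$, we conclude that
\[
1\ll\lambda+e^{-m}+\zeta/\lambda\le e^{-t_0}+e^{-m_0}+\zeta e^{t_0+R_0}.
\]
This is false if $t_0$ and $m_0$ are large and $\zeta$ is small in terms of $t_0$ and $R_0$.
\end{proof}

\subsection{The Lyapunov weight}
For $L>0$, let $[\omega]_L$ be the shortest prefix of $\omega$ with $S\ge L$, and put
\[
V_L(\omega)=\exp\bigl(\epsilon_0(S([\omega]_L)-L)\bigr)\ge1.
\]
There is $C_2\ge1$ such that, for all $L$ and all words $v$ with $S(v)<L$,
\begin{equation}\label{eq:overshoot}
\E[V_L\mid\omega\text{ begins with }v]\le C_2.
\end{equation}
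Indeed, put $S_n=S(\gamma_1\cdots\gamma_n)$ and let $n$ range over integers at least the length of $v$. Then $V_L\le\sum_n\one_{S_n<L}\,e^{\epsilon_0(S_n-L)}e^{\epsilon_0(S(\gamma_{n+1})+C_1)}$. The last factor is independent of $S_n$ and has finite mean. Since $S_{n+1}\ge S_n+1$, we have $\sum_n\one_{S_n<L}\,e^{\epsilon_0(S_n-L)}\le(1-e^{-\epsilon_0})^{-1}$, and \eqref{eq:overshoot} follows.

We now fix the constants. Define $R_0$ by $e^{\epsilon_0R_0}=8C_2$. Choose $m\ge m_0$ with $e^{-\epsilon_0m}\le\frac14$ and $m\ge R_0+C_1+\max_kS(u_k)$. With $c$ from Lemma~\ref{lem:cancel}, put
\[
c'=c\min_kp(u_k),\qquad\epsilon=\frac{c'}{8C_2},\qquad L'=\log|\pi|+t_0>0,\qquad L=L'+m.
\]
Define
\[
Q(H)=\E\bigl[N_{[\omega]_L}(H)^2\,(1+\epsilon V_L(\omega))\bigr].
\]

\begin{lemma}\label{lem:contract}
There is $\kappa<1$, independent of $\pi$, such that $Q(\cM^mH)\le\kappa Q(H)$ for all Lipschitz $H$.
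\end{lemma}

\begin{proof}
Write $\omega=w\omega'$ with $w\in\cH^m$, and let $v=[\omega']_{L'}$. We compute $Q(\cM^mH)$ using $\omega'$, and first condition on $v$.

As $[\omega']_L$ extends $v$, \eqref{eq:LY} gives $N_{[\omega']_L}(\cM^mH)\le\overline N_v$. If $V_{L'}(\omega')\le8C_2$, then Lemma~\ref{lem:cancel} applies to $v$ and provides an index $k$. With conditional probability $p(u_k)$, the sequence $\omega'$ begins with $vu_k$. In that case $[\omega']_L$ extends $vu_k$, because $S(vu_k)\le L$, and so $N_{[\omega']_L}(\cM^mH)^2\le(1-c)\overline N_v^{\,2}$. Moreover,
\[
\E[V_L(\omega')\mid v]\le C_2+\tfrac14V_{L'}(\omega').
\]
This follows from \eqref{eq:overshoot} if $S(v)<L$, and from $V_L=e^{-\epsilon_0m}V_{L'}$ otherwise. Therefore $Q(\cM^mH)\le\E[\overline N_v^{\,2}\,\Upsilon]$, where
\[
\Upsilon=1+\epsilon C_2+\tfrac\epsilon4V_{L'}(\omega')-c'\one_{V_{L'}(\omega')\le8C_2}>0.
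\]
Since $S(wv)\ge m+L'=L$, the word $[\omega]_L$ is a prefix of $wv$. As $w$ is independent of $\omega'$,
\begin{equation}\label{eq:Q}
Q(\cM^mH)\le\E[N_{wv}(H)^2\,\Upsilon]\le\E[N_{[\omega]_L}(H)^2\,\Upsilon].
\end{equation}

Next, let $wv'$ be the longer of the two prefixes $w$ and $[\omega]_L$ of $\omega$, and let $\cF$ be the $\sigma$-algebra it generates. Its length is a stopping time, and $v'$ is a prefix of $v$. We claim that
\begin{equation}\label{eq:drift}
\E[V_{L'}(\omega')\mid\cF]\le\max\{C_2,V_L(\omega)\}.
\end{equation}
If $S(v')<L'$, this is \eqref{eq:overshoot}. Otherwise $v'=v$ is nonempty, so $wv=[\omega]_L$, and $S(v)-L'\le S(wv)-L$ proves the claim.

On the event $V_L(\omega)\le4C_2$, Markov's inequality and \eqref{eq:drift} give $\mathbb P(V_{L'}(\omega')\le8C_2\mid\cF)\ge\frac12$. Hence
\[
\E[\Upsilon\mid\cF]\le1+2\epsilon C_2-c'/2=1-c'/4.
\]
On the event $V_L(\omega)>4C_2$, \eqref{eq:drift} gives
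\[
\E[\Upsilon\mid\cF]\le1+\tfrac\epsilon2V_L(\omega)\le\frac{1+\epsilon/2}{1+\epsilon}\,(1+\epsilon V_L(\omega)).
\]
Since $[\omega]_L$ is $\cF$-measurable, the lemma follows from \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
The point $x(\omega)$ lies in $[\omega]_LB$ and has law $\nu$. Together with \eqref{eq:overshoot} for the empty word, this gives
\[
\|H\|_{L^2(\nu)}^2\le Q(H)\ll\|H\|_{\Lip}^2.
\]
By stationarity and Jensen's inequality, $\cM$ has norm at most $1$ on $L^2(\nu)$. So Lemma~\ref{lem:contract} proves the theorem for $a=0$.

For general $a$, consider the holomorphic $L^2(\nu)$-valued function $s\mapsto\cM_{s,\rho}^nH$ on the disc of radius $\frac12\min\{b_0,\epsilon_0\}$ about $ib$. Its norm is at most $C_3^n\|H\|_\infty$ on the disc, for a constant $C_3$. On the vertical diameter it is at most $Ce^{-\eta n}\|H\|_{\Lip}$, by the case $a=0$ with $b_0/2$. Apply the two-constants theorem on each half disc. At $a+ib$ it gives the bound $(Ce^{-\eta n})^{1-\vartheta}C_3^{\vartheta n}\|H\|_{\Lip}$, where $\vartheta=\vartheta(a)$ is the harmonic measure of the semicircle. Since $\vartheta(a)\to0$ as $a\to0$, the theorem follows.
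\end{proof}

\section{Renewal theorem}\label{sec:renewal}
For a function $\Phi$ on $B\times AM$, define
\[
P\Phi(x,\ell)=\sum_{\gamma\in\cH}p(\gamma)\Phi(\gamma x,\sigma(\gamma,x)\ell),\qquad\cR\Phi=\sum_{n\ge0}P^n\Phi.
\]
If $\Phi$ is bounded and supported in $\{|\tm|\le R\}$, then $|\cR\Phi|\le(2R+1)\|\Phi\|_\infty$ and $\cR\Phi=0$ on $\{\tm>R\}$, since each step increases $\tm$ by at least $1$. Put $\bar\tau=\sum_\gamma p(\gamma)\int\tau(\gamma,x)\,d\nu(x)$ and $\langle\Phi\rangle=\iint\Phi\,d\nu\,d\ell$.

\begin{theorem}\label{thm:renewal}
There is $\epsilon_2\in(0,\epsilon_0/2)$ with the following property. Let $\Phi(x,\ell)=H(x)\varphi(\ell)$, where $H$ is Lipschitz and $\varphi$ is bounded, measurable, and supported in $\{|\tm|\le R\}$. Then $f=\cR\Phi-\bar\tau^{-1}\langle\Phi\rangle\one_{\tm\le0}$ satisfies
\[
\|e^{-\epsilon_2\tm}f\|_{L^2(d\nu\,d\ell)}\ll_R\|H\|_{\Lip}\|\varphi\|_\infty.
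\]
\end{theorem}

\begin{proof}
The operator $\cM_{0,1}$ fixes constants, preserves $\nu$-integrals, and multiplies Lipschitz constants by at most $e^{-1}$. So it has a spectral gap on $\Lip(B,\mathbb C)$, with simple leading eigenvalue $1$. By \eqref{eq:words} and the exponential moment, $s\mapsto\cM_{s,1}$ is holomorphic near $0$ on this space. By perturbation theory, the leading eigenvalue is $1-\bar\tau s+O(s^2)$, and
\begin{equation}\label{eq:pole}
(1-\cM_{s,1})^{-1}-\frac{\nu(\cdot)}{\bar\tau s}
\end{equation}
extends holomorphically to a neighborhood of a disc $|s|\le3b_0$. Take $0<b_0<\inf_{\rho\ne1}|\rho|$, and let $\epsilon_1<\min\{b_0,\epsilon_0\}$ be as in Theorem~\ref{thm:spectral}.

We use the transform $\hat\Phi_s(x)=\int_\R\Phi(x,a_t\,\cdot)e^{st}dt\in L^2(M)$, and denote components in $V_\rho$ by a second subscript. A change of variables gives $\widehat{P\Phi}_{s,\rho}=\cM_{s,\rho}\hat\Phi_{s,\rho}$. For $\Re s>0$, we therefore have, in $L^2(\nu;L^2(M))$,
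\[
\hat f_s=\sum_\rho\sum_{n\ge0}\cM_{s,\rho}^n(H\hat\varphi_{s,\rho})-\frac{\langle\Phi\rangle}{\bar\tau s}.
\]
By Theorem~\ref{thm:spectral}, orthogonality of the $V_\rho$, and \eqref{eq:pole}, this extends holomorphically to $|\Re s|<\epsilon_1$. The pole at $0$ cancels because $\nu(H)\hat\varphi_{0,1}=\langle\Phi\rangle$. In this strip,
\[
\|\hat f_s\|\ll_R\|H\|_{\Lip}\Bigl(\|\hat\varphi_s\|_{L^2(M)}+\frac{\|\varphi\|_\infty}{1+|s|}\Bigr).
\]
By Plancherel's theorem, the $L^2$ norms of $\hat f$ on vertical lines in the strip are $O_R(\|H\|_{\Lip}\|\varphi\|_\infty)$. The Paley--Wiener theorem for Hilbert space valued functions on a strip gives the result with $\epsilon_2=\epsilon_1/2$.
\end{proof}

\section{Exponential mixing of the frame flow}\label{sec:mixing}
We prove the following stronger form of Theorem~\ref{thm:main}(2).

\begin{theorem}\label{thm:onesided}
For every $\alpha\in(0,1]$, there are $C,\eta>0$ such that $|\Cor_t(\phi,\psi)|\le C\|\phi\|_\alpha^+\|\psi\|_\alpha^-e^{-\eta t}$ for all bounded continuous $\phi,\psi$ and all $t\ge0$.
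\end{theorem}

We may assume that $\alpha\le\beta$, $\|\psi\|_\alpha^-\le1$, and $t$ is large. Below, $\eta>0$ may decrease from line to line, and constants may depend on $\alpha$ but not on $\phi$ or $\psi$.

\begin{lemma}\label{lem:equi}
There is a number $I(\psi)\in[-1,1]$ such that, for all measurable $\Phi$ on $B\times AM$ supported in $\{|\tm|\le R\}$,
\[
\Bigl|\iint\Phi(x,\ell)\bigl(\psi(n_x\ell a_t)-I(\psi)\bigr)\,d\nu\,d\ell\Bigr|\ll_Re^{-\eta t}\sup_\ell\|\Phi(\cdot,\ell)\|_{C^\alpha(B,D)}.
\]
\end{lemma}

\begin{proof}
First let $\Phi=H\varphi$ be as in Theorem~\ref{thm:renewal}, with $\|H\|_{\Lip}\|\varphi\|_\infty\le1$. Write $t=t_1+t_2$ with $t_1\ge R$ and $t_2\ge0$. Put $x_n=x(T^n\omega)$, $\sigma_n=\sigma(\gamma_1\cdots\gamma_n,x_n)$, and $\tau_n=\tm(\sigma_n)$. Then $\tau_0=0$ and $\tau_{n+1}-\tau_n=\tau_1\circ T^n\ge1$.

If $|\tm(\ell)|\le R$, there is a unique $n$ with $\tau_n\le\tm(\ell)+t_1<\tau_{n+1}$. By \eqref{eq:cocycle}, $\Gamma n_{x_0}=\Gamma n_{x_n}u\sigma_n^{-1}$ with $u\in N^-$ bounded. So \eqref{eq:stable} gives
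\[
\psi(n_{x_0}\ell a_t)=\sum_{n\ge0}\Psi(T^n\omega,\sigma_n^{-1}\ell a_{t_1})+O(e^{-\alpha t_2}),
\]
where $\Psi(\omega,\ell)=\one_{0\le\tm(\ell)<\tau_1(\omega)}\,\psi(n_{x(\omega)}\ell a_{t_2})$. Multiply by $\Phi(x_0,\ell)$ and integrate. The first $n$ letters are independent of $T^n\omega$, so a change of variables in $\ell$ yields
\[
\iint\Phi(x,\ell)\psi(n_x\ell a_t)\,d\nu\,d\ell=\E\int\cR\Phi(x(\omega),\ell a_{-t_1})\Psi(\omega,\ell)\,d\ell+O_R(e^{-\alpha t_2}).
\]
By the exponential moment, $\E\int e^{2\epsilon_2\tm(\ell)}\one_{0\le\tm(\ell)<\tau_1}\,d\ell<\infty$. Theorem~\ref{thm:renewal} and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq:two}
\iint\Phi(x,\ell)\psi(n_x\ell a_t)\,d\nu\,d\ell=\langle\Phi\rangle I_{t_2}+O_R(e^{-\epsilon_2t_1}+e^{-\alpha t_2}),
\end{equation}
where $I_{t_2}=\bar\tau^{-1}\E\int\Psi\,d\ell\in[-1,1]$.

Fix one $\Phi$ with $\langle\Phi\rangle\ne0$, compare two values $t_2\le t_2'$ in \eqref{eq:two}, and let $t\to\infty$. This gives $|I_{t_2}-I_{t_2'}|\ll e^{-\alpha t_2}$. So $I_{t_2}$ converges at this rate to a limit $I(\psi)$. Taking $t_1=t_2=t/2$ gives an exponential error for product functions.

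For general $\Phi$, take a partition of unity $(H_i)$ on $B$ subordinate to balls of radius $\epsilon$ with centers $x_i\in B$, such that $\sum_i\|H_i\|_{\Lip}\ll\epsilon^{-C}$. Replacing $\Phi$ by $\sum_iH_i(x)\Phi(x_i,\ell)$ costs $O_R(\epsilon^\alpha)$ times the H\"older norm. Take $\epsilon=e^{-ct}$ with $c>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Put $\psi_0=\psi-I(\psi)$. Fix $\chi\in C_{\mathrm c}^\infty(\Gamma\backslash G)$ with $0\le\chi\le1$ and $\chi(g)=1$ whenever $d(go,\Gamma o)\le R_1$. We first show that
\begin{equation}\label{eq:local}
|\m(\chi\phi\cdot\psi_0\circ a_t)|\ll e^{-\eta t}\|\phi\|_\alpha^+.
\end{equation}
Assume $\|\phi\|_\alpha^+\le1$. Write $\chi=\sum_{\gamma}\tilde\chi(\gamma\,\cdot)$, with $\tilde\chi$ smooth and compactly supported in $\{g^+\ne\infty\}$. By \eqref{eq:product} and \eqref{eq:stable}, the integral in \eqref{eq:local} equals
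\[
\iint\Phi(x,\ell)\psi_0(n_x\ell a_t)\,d\mu\,d\ell+O(e^{-\alpha t}),\qquad\Phi(x,\ell)=\int\kk(y,x)(\tilde\chi\phi)(g_{y,x}\ell)\,d\mu_o^-(y).
\]
The function $\Phi$ has bounded $C^\alpha$ norm and is supported in a fixed compact subset of $N^+\times AM$. Fix a compactly supported Lipschitz $f\ge0$ which equals $1$ on the projection of this set to $N^+$, and insert $f\mu=\sum q_f(\gamma)\gamma_*\nu$. By Proposition~\ref{prop:model}(3), the terms with $S(\gamma)>t/2$ contribute $O(e^{-\eta t})$. For the other terms, put
\[
\Phi_\gamma(x,\ell)=\Phi(\gamma x,\sigma(\gamma,x)a_{-S(\gamma)}\ell),\qquad x\in B.
\]
Since $\gamma^{-1}\infty\notin2B$, Lemma~\ref{lem:distortion} shows that the $\Phi_\gamma$ have uniformly bounded supports and H\"older norms. By \eqref{eq:cocycle} and \eqref{eq:stable},
\[
\iint\Phi(\gamma x,\ell)\psi_0(n_{\gamma x}\ell a_t)\,d\nu\,d\ell=\iint\Phi_\gamma(x,\ell)\psi_0(n_x\ell a_{t-S(\gamma)})\,d\nu\,d\ell+O(e^{-\alpha t/2}).
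\]
So Lemma~\ref{lem:equi} proves \eqref{eq:local}.

To remove $\chi$, put $\chi_k=\prod_{j=1}^k(1-\chi\circ a_{-j})$. Then $\|\chi_k\|_\alpha^+\ll1+k$ by \eqref{eq:stable}. With $n=\lfloor t/2\rfloor$, we have
\[
1=\sum_{k=0}^n(\chi\chi_k)\circ a_k+\prod_{k=0}^n(1-\chi\circ a_k).
\]
By Proposition~\ref{prop:LDP}(2), the last product has exponentially small integral. Invariance of $\m$ and \eqref{eq:local} give, for $\|\phi\|_\alpha^+\le1$,
\[
|\m(\phi\cdot\psi_0\circ a_t)|\le\sum_{k=0}^n\bigl|\m\bigl(\chi\chi_k(\phi\circ a_{-k})\cdot\psi_0\circ a_{t-k}\bigr)\bigr|+O(e^{-cn})\ll e^{-\eta t}.
\]
Taking $\phi=1$ shows that $I(\psi)=\m(\psi)$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of (1)$\Rightarrow$(2)$\Rightarrow$(3) in Theorem~\ref{thm:main}, and of Theorem~\ref{thm:orders}]
Theorem~\ref{thm:onesided} gives (2) with a constant $C_\alpha$. We also have $|\Cor_t(\phi,\psi)|\le2\|\phi\|_\infty\|\psi\|_\infty$, and $\min\{2,C_\alpha e^{-\eta t}\}\le3e^{-\eta_\alpha t}$ for small $\eta_\alpha>0$. So (2) holds with $C=3$, and it clearly implies (3).

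For Theorem~\ref{thm:orders} we use one-sided regularity, as is also done in \cite{Wu26}. By \eqref{eq:stable}, the function $\psi=\prod_{j\ge1}\phi_j\circ a_{t_j-t_1}$ satisfies $\|\psi\|_\alpha^-\le\prod_{j\ge1}\|\phi_j\|_{C^\alpha}$. Apply Theorem~\ref{thm:onesided} to $\phi_0$ and $\psi$, and induct on $k$.
\end{proof}

\section{Necessity of strong positive recurrence}\label{sec:converse}
In this section $\Gamma$ is only assumed to be non-elementary. We first assume Theorem~\ref{thm:main}(3) and prove SPR. Fix an $M$-invariant $\chi\in C_{\mathrm c}^\infty(\Gamma\backslash G)$ with $0\le\chi\le1$ and $\m(\chi)>0$. For $s\ge0$, define
\[
h_s=\exp\Bigl(-\int_0^s\chi\circ a_{-r}\,dr\Bigr),\qquad U(s)=\m(h_s),\qquad f(s)=\m(\chi h_s).
\]
Differentiating $h_s\circ a_s=\exp(-\int_0^s\chi\circ a_r\,dr)$ gives
\begin{equation}\label{eq:kill}
1-h_t\circ a_t=\int_0^t(\chi h_s)\circ a_s\,ds,\qquad U'=-f.
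\end{equation}
The function $\log h_s$ is Lipschitz along $N^+AM$, uniformly in $s$. Indeed, it is $M$-invariant, its derivative along $A$ is $\chi\circ a_{-s}-\chi$, and the derivatives of $\chi\circ a_{-r}$ along $N^+$ are $O(e^{-r})$.

\subsection{A mixing estimate with relative error}
\begin{lemma}\label{lem:relative}
There are $c,L>0$ such that $|\Cor_t(\chi h_s,\chi)|\ll e^{-ct}f(s+L)$ for all $s,t\ge0$.
\end{lemma}

\begin{proof}
The correlation $\Cor_t(\phi,\chi)$ depends only on the $M$-average of $\phi$. So the Fr\'echet space of smooth functions supported in a given compact set is the union of the closed, convex, symmetric sets
\[
\{\phi:|\Cor_t(\phi,\chi)|\le ne^{-t/n}\text{ for all }t\ge0\},\qquad n\ge1.
\]
By Baire's theorem, one of them is a neighborhood of $0$. This gives a uniform exponential bound in terms of some $C^k$ norm. By mollification,
\begin{equation}\label{eq:Baire}
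|\Cor_t(\phi,\chi)|\ll e^{-ct}\|\phi\|_{C^\beta}
\end{equation}
for $\phi$ supported in a given compact set, with constants depending on that set.

Write $\chi$ as a finite sum of functions $\chi_i=\sum_\gamma\tilde\chi_i(\gamma\,\cdot)$, where each $\tilde\chi_i$ is smooth and supported in the interior of a box
\[
\mathcal U=\{g_{y,x}\ell:y\in Y,\ (x,\ell)\in\Pi\},\qquad\Pi=E\times\{|\tm|\le R\}.
\]
Here $Y\subset\partial\X$ and $E\subset N^+$ are disjoint compact sets and $\Lambda\not\subset E$. It suffices to treat one $\chi_i$, for all large $L$. We may assume that the interior of $E$ has positive $\mu$-measure, since otherwise $\chi_i=0$ almost everywhere.

Choose a smooth function $\xi$ on $\partial\X$, supported away from $E$, with $\mu_o^-(\xi)=1$. Given a H\"older function $\Phi$ supported in $\Pi$, apply \eqref{eq:Baire} to the sum of the $\Gamma$-translates of $g_{y',x}\ell\mapsto\xi(y')\Phi(x,\ell)/\kk(y',x)$. By \eqref{eq:stable}, replacing $y'$ by $y\in Y$ changes $\chi(g_{y',x}\ell a_t)$ by $O(e^{-t})$. Taking $c\le1$, we get from \eqref{eq:product} that, uniformly in $y\in Y$,
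\begin{equation}\label{eq:plaque}
\Bigl|\iint\Phi(x,\ell)\bigl(\chi(g_{y,x}\ell a_t)-\m(\chi)\bigr)\,d\mu\,d\ell\Bigr|\ll e^{-ct}\|\Phi\|_{C^\beta}.
\end{equation}

Let $h_s^*(y)=\min_{(x,\ell)\in\Pi}h_s(g_{y,x}\ell)$. By the uniform Lipschitz bound for $\log h_s$, the function $\Phi(x,\ell)=\kk(y,x)(\tilde\chi_ih_s)(g_{y,x}\ell)$ has $C^\beta$ norm $O(h_s^*(y))$. Integrating \eqref{eq:plaque} over $y$ gives
\[
|\Cor_t(\chi_ih_s,\chi)|\ll e^{-ct}\int_Yh_s^*\,d\mu_o^-.
\]
Next apply \eqref{eq:plaque} to one fixed $\Phi\ge0$ with positive integral. For large $L$, it shows that $\iint_\Pi\chi(g_{y,x}\ell a_L)\,d\mu\,d\ell\gg1$ for all $y\in Y$. Hence
\[
\int_Yh_s^*\,d\mu_o^-\ll\int_{\mathcal U}h_s\cdot(\chi\circ a_L)\,d\tilde\m\ll\m(h_s\cdot\chi\circ a_L)\le e^Lf(s+L),
\]
where the last step uses $h_{s+L}\circ a_L\ge e^{-L}h_s$.
\end{proof}

\subsection{The survival probability}
\begin{lemma}\label{lem:survival}
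There is $\epsilon>0$ such that $U(t)\ll e^{-\epsilon t}$.
\end{lemma}

\begin{proof}
Multiply the first identity in \eqref{eq:kill} by $\chi\circ a_t$ and integrate. We obtain
\[
\m(\chi)-f(t)=\m(\chi)(1-U(t))+\int_0^t\Cor_{t-s}(\chi h_s,\chi)\,ds.
\]
Lemma~\ref{lem:relative} then gives the renewal inequality
\[
U(t)\ll f(t)+\int_0^te^{-c(t-s)}f(s+L)\,ds.
\]
For $0<\epsilon\le c/2$ and $n\in\N$, put $w(t)=e^{\epsilon\min\{t,n\}}$. Then $w(t)\le e^{\epsilon(t-s)}w(s+L)$ for $s\le t$. Integrate the inequality against $w$, and then integrate by parts using $f=-U'$:
\[
\int_0^nUw\,dt\le C\int_0^\infty fw\,dt\le C\Bigl(1+\epsilon\int_0^nUw\,dt\Bigr).
\]
Here $C$ is independent of $\epsilon$ and $n$. If $C\epsilon\le\frac12$, letting $n\to\infty$ gives $\int_0^\infty U(t)e^{\epsilon t}dt\le2C$. As $U$ is nonincreasing, the lemma follows.
\end{proof}

\begin{proof}[Proof of (3)$\Rightarrow$(1) in Theorem~\ref{thm:main}]
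The support of $\mu_o^-$ has more than one point. So we can fix $R'$ such that (G2) holds and, uniformly in $x$, the set of $y$ for which the geodesic $(y,x)$ meets $B(o,R'-1)$ has $\mu_o^-$-measure bounded below. Put
\[
E_\gamma=\{g\in G:d(go,o)\le R',\ g^+\in\cO_{R'}(\gamma)\}.
\]
Then $\tilde\m(E_\gamma)\gg W(\gamma)$. These sets lie in one compact set, and those with $n\le|\gamma|<n+1$ have overlap bounded independently of $n$. For such $\gamma$ and $g\in E_\gamma$, we have $d(ga_no,\gamma o)\le3R'+1$.

Choose $R$ so that $d(go,\Gamma o)\le R-2$ on $\supp\chi$, and suppose also that $\gamma\in\Gamma_R$. By fellow traveling, $ga_s\notin\supp\chi$ for $C\le s\le n-C$, where $C$ depends only on $R$ and $R'$. Thus $h_n(ga_n)\ge e^{-2C}$ on $E_\gamma$. By Lemma~\ref{lem:survival},
\[
\sum_{\gamma\in\Gamma_R,\ n\le|\gamma|<n+1}W(\gamma)\ll\m(h_n\circ a_n)=U(n)\ll e^{-\epsilon n}.
\]
Therefore $\delta^\infty\le\delta(\Gamma_R)\le\delta-\epsilon$.
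\end{proof}

\subsection{Groups which are not Zariski dense}
\begin{proof}[Proof of Theorem~\ref{thm:geodesic}]
The proof of (3)$\Rightarrow$(1) did not use Zariski density, so only (1)$\Rightarrow$(2) remains. Let $\X'$ be the smallest complete totally geodesic submanifold of $\X$ whose boundary contains $\Lambda$. It is a $\Gamma$-invariant rank one symmetric space, and the Gibbs measure is carried by $\Gamma\backslash\mathrm T^1(\X')$. By (G1), we may take $o\in\X'$.

The group $\Gamma$ acts on $\X'$ with finite kernel. Let $\Gamma'$ be the intersection of its image with $G'=\operatorname{Isom}(\X')^\circ$, which has finite index in that image. As $\Gamma'$ fixes no boundary point, its Zariski closure is reductive. By the Karpelevich--Mostow theorem, this closure has a totally geodesic orbit, which equals $\X'$ by minimality. So $\Gamma'$ is Zariski dense in $G'$.

The Patterson densities of $\Gamma$ restrict to those of $\Gamma'$, and $\Gamma o$ is within bounded distance of $\Gamma'o$. Hence the conclusions of Proposition~\ref{prop:LDP} pass from $\Gamma$ to $\Gamma'$, after enlarging $R_1$ and normalizing the metric of $\X'$. So Theorem~\ref{thm:onesided} holds on $\Gamma'\backslash G'$. Applying it to the lifts of H\"older functions on $\Gamma\backslash\mathrm T^1(\X')$ finishes the proof.
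\end{proof}

\end{document}
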